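\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\oa}{\mathbf{a}}
\newcommand{\ob}{\mathbf{b}}
\newcommand{\oc}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dimH}{dim_H}
\DeclareMathOperator{\dimP}{dim_P}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title[Pinned Distances Below Dimension One]{Bisectors, Surrogate Points, and Pinned Distances Below Dimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an analytic subset of the plane with Hausdorff dimension $s\leq 1$. We show that the supremum of the Hausdorff dimensions of its pinned distance sets is at least $\kappa(s)s$, where $\kappa(s)$ is explicit, always exceeds $0.852$, and tends to the Katz--Tardos exponent $0.8641\ldots$ as $s\to0$. This improves the bound $3s/4$ of Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo, and Stull. For $s\leq 0.87$ we also show that the supremum of their packing dimensions is at least $s$, which is best possible. Both results come from lower bounds on the Kolmogorov complexity of the distance between two independent points.
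\end{abstract}

\maketitle

\section{Introduction}

A lower bound on the dimension of a set can often be reduced to a lower bound on the Kolmogorov complexity of one of its points~\cite{LutLut18}. We use this approach to study the \emph{pinned distance sets}
\[\Delta_xE=\{|x-y|\mid y\in E\}\]
of an analytic set $E\subseteq\R^2$ with $s=\dimH E\leq1$. The natural conjecture, a pinned and low-dimensional form of Falconer's, is that $\sup_{x\in E}\dimH(\Delta_xE)\geq s$. Shmerkin and Wang~\cite{ShmWang} proved this when $E$ has equal Hausdorff and packing dimensions. For general $E$, the bounds of~\cite{ShmWang} and of Fiedler and Stull~\cite{FieStu} were raised to $3s/4$ by Cholak, Cs\"ornyei, N.~Lutz, P.~Lutz, Mayordomo, and Stull~\cite{CCLLMS}.

Throughout the paper, with $\mathrm e$ the base of the natural logarithm, let
\[\alpha=\frac{10-3\mathrm e}{24-7\mathrm e}=0.3711\ldots\qquad\text{and}\qquad\kappa(s)=\frac{4-\alpha s}{5-\alpha-\alpha s}.\]
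Our main result, Theorem~\ref{thm:classical}(i), is that
\begin{equation}\label{eq:introH}
\sup_{x\in E}\dimH(\Delta_xE)\geq\kappa(s)\,s.
\end{equation}
The function $\kappa$ decreases from $\kappa(0)=0.8641\ldots$ to $\kappa(1)=0.8522\ldots$, and it exceeds $6/7$ for $s\leq0.61$. We do not reach the conjectured bound for Hausdorff dimension. We do reach it for packing dimension, over most of the range: Theorem~\ref{thm:classical}(ii) says that
\begin{equation}\label{eq:introP}
\sup_{x\in E}\dimP(\Delta_xE)\geq s\qquad\text{whenever }s\leq0.87.
\end{equation}
No regularity of $E$ is assumed here. A subset of a line with Hausdorff and packing dimension $s$ shows that~\eqref{eq:introP} is sharp.

Here is the idea behind~\eqref{eq:introH}. Let $x$ be the pin and $y$ an independent point, and work at a precision $r$ where $|x-y|$ has its lowest information density. If $x$ and $|x-y|$ fail to determine $y$, then the circle about $x$ through $y$ carries many \emph{surrogates} for $y$, points whose complexities are the same as those of $y$. Choose two of them that are as close together as possible, say at distance $2^{-ur}$. Their perpendicular bisector passes within about $2^{-(1-u)r}$ of $x$, and whatever it reveals about $x$ must be paid for by the complexity of $|x-y|$. The Furstenberg set estimate of Ren and Wang~\cite{RenWang} shows that it reveals a great deal if its direction is complex. That direction is the average of two angles at $x$, so its complexity is controlled by a theorem of Katz and Tardos~\cite{KatTar} on sums.

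The difficulty is that the bisector does not see the last $ur$ digits of $x$, which could hold much of the information in $x$. We deal with this by a second use of the Furstenberg estimate. If the pin has fresh information at precision $tr$, and the position of $y$ on its circle has fresh information at precision $\tau r$, then the two contributions \emph{add} in the distance at precision $(t+\tau)r$ (Lemma~\ref{lem:add}). By the choice of $r$, the last digits of the distance hold little information. A density lemma for sumsets then shows that the information lost with the last digits of the pin is made up elsewhere (Lemma~\ref{lem:flat}).

Several ingredients are adapted from earlier work. Surrogate points were introduced to this problem in~\cite{CCLLMS}, and bisectors appear in Stull's effective argument~\cite{Stull}. The use of neighboring points on circles is due to Sz\'ekely~\cite{Szekely}, and the passage to sums of angles is due to Solymosi and T\'oth~\cite{SolTot}, both for finite sets; $\kappa(0)$ is the exponent that Katz and Tardos obtained by that method. Linearizing the distance on short ranges of scales follows~\cite{KelShm,ShmWang}, and Cs\"ornyei and Stull~\cite{CsoStu} have already used the Ren--Wang theorem to bound complexities.

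There has been much recent progress on neighboring questions. Iosevich and Yavicoli~\cite{IosYav} obtained a pinned bound above $0.7813$ for sets of dimension greater than one. OpenAI proved the unpinned Falconer conjecture~\cite{OAIFal} (see also~\cite{BIY}), and showed that every set of $n$ points in the plane has a pin with $n^{1-o(1)}$ distinct distances~\cite{OAIPin}. These statements do not cover the problem considered here, and we do not use them.

\section{Preliminaries}

\subsection{Kolmogorov Complexity}

We write $K(\sigma\mid\tau)$ for conditional prefix complexity relative to a fixed oracle $A$, which is left out of the notation. Logarithms have base $2$. We need four standard facts about strings of length $O(r)$; see~\cite{LiVit}.
\begin{enumerate}
\item[(K1)] $K(\sigma,\tau)=K(\tau)+K(\sigma\mid\tau)+O(\log r)$, and likewise given any third string.
\item[(K2)] $\sum_\sigma2^{-K(\sigma\mid\tau)}\leq1$. In particular, at most $2^m$ strings satisfy $K(\sigma\mid\tau)\leq m$.
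\item[(K3)] If a set $W$ containing $\sigma$ can be computably enumerated from $\tau$ and $O(\log r)$ further bits, then $K(\sigma\mid\tau)\leq\log|W|+O(\log r)$.
\item[(K4)] If a probability distribution $m$ is uniformly computable from $\tau$ and $r$, then $K(\sigma\mid\tau)\leq-\log m(\sigma)+O(\log r)$.
\end{enumerate}
For $z\in\R^n$, let $\lfloor z\rfloor_r\in2^{-r}\Z^n$ be the result of rounding each coordinate down. Put $K_r(z)=K(\lfloor z\rfloor_r)$ and $K_{t,r}(z\mid z')=K(\lfloor z\rfloor_t\mid\lfloor z'\rfloor_r)$.

\subsection{Normalized Complexity}

Passing to a limit removes the error terms. Let $\U$ be a nonprincipal ultrafilter on $\N$. We call $r\in\N$ the \emph{stage}. An \emph{object} is a sequence $\oa=(\oa(r))_{r\in\N}$ of strings of length $O(r)$. Define
\[H(\oa\mid\ob)=\lim_{r\to\U}\frac{K(\oa(r)\mid\ob(r))}{r},\qquad I(\oa:\ob\mid\oc)=H(\oa\mid\oc)-H(\oa\mid\ob,\oc).\]
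By (K1), $H$ and $I$ obey the same chain rules as Shannon entropy and mutual information, and $I$ is symmetric and nonnegative. We say that $\ob$ \emph{determines} $\oa$ if $H(\oa\mid\ob)=0$.

In this setting a \emph{point} is a bounded sequence $z=(z(r))_{r\in\N}$ in $\R^n$, and geometric operations are performed stage by stage. For real $t\geq0$, let
\[z_t=\big(\lfloor z(r)\rfloor_{\lfloor tr\rfloor}\big)_{r\in\N},\]
which is both an object and a point. The function $t\mapsto H(z_t\mid\oc)$ is nondecreasing and $n$-Lipschitz, and it vanishes at $0$. Write $z\equiv_tz'$ if $|z-z'|\leq2^{-tr+o(r)}$ along $\U$. If some $z'\equiv_tz$ can be computed from $\oa$ and $O(\log r)$ further bits, then $\oa$ determines $z_t$.

For an angle $\psi$, let $n(\psi)=(-\sin\psi,\cos\psi)$. The line through a planar point $z$ with angle $\psi$ is represented by the point
\[\ell(z,\psi)=(\psi,\,z\cdot n(\psi)).\]

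\subsection{Incidences, Radial Projections, and Sums}

Our proofs rest on three known theorems. A nonempty finite set $P\subseteq\delta\Z^2$ is a \emph{$(\delta,a,C)$-set} if each ball of radius $\rho\in[\delta,1]$ contains at most $C\rho^a|P|$ of its points. For $a\in[0,2]$ and $b\in(0,1]$, let
\begin{equation}\label{eq:phi}
\phi(a,b)=\min\Big\{a,\frac{a+b}2,1\Big\}=\frac{\min\{a,b\}+\min\{a,2-b\}}2\geq\frac a2.
\end{equation}
The first theorem is~\cite[Theorem 4.1]{RenWang}, with dyadic squares and tubes replaced by the parameters of points and lines.

\begin{theorem}[Ren and Wang~\cite{RenWang}]\label{thm:RW}
Given $a\in(0,2]$, $b\in(0,1]$, $C\geq1$, and $\eps>0$, there is an $\eta>0$ such that the following holds for all small dyadic $\delta$. Let $P,L\subseteq\delta\Z^2\cap[-C,C]^2$, where $P$ is a $(\delta,a,\delta^{-\eta})$-set. Suppose that for each $p\in P$ there is a $(\delta,b,\delta^{-\eta})$-set of exactly $M$ pairs $(\psi,q)\in L$, all satisfying $|p\cdot n(\psi)-q|\leq C\delta$. Then $|L|\geq M\delta^{-\phi(a,b)+\eps}$.
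\end{theorem}

A measure is \emph{$s$-Frostman} if it gives mass $O(\rho^s)$ to every ball of radius $\rho$. The second theorem is quoted in the form recorded in~\cite[Theorem 2.2]{CsoStu}.

\begin{theorem}[Orponen, Shmerkin, and Wang~\cite{OSW}]\label{thm:OSW}
Let $0<s<s'\leq1$, and let $\mu_1,\mu_2$ be $s'$-Frostman probability measures on $\R^2$ that have disjoint compact supports and vanish on lines. There are a Borel set $\Gamma$ with $(\mu_1\times\mu_2)(\Gamma)>0$ and a constant $C$ such that
\[\mu_1\{x\in T\mid(x,y)\in\Gamma\}\leq C\rho^s\]
for every $y$, every $\rho>0$, and every strip $T$ of width $\rho$ that contains $y$.
\end{theorem}

\begin{theorem}[Katz and Tardos~\cite{KatTar}]\label{thm:KT}
For every $\eps>0$ there are $k\in\N$ and $c>0$ with the following property. If the entries of a real $N\times k$ matrix $(a_{mi})$ are pairwise distinct, then
\[\big|\{a_{mi}+a_{mj}\mid1\leq m\leq N,\ 1\leq i<j\leq k\}\big|\geq cN^{\alpha-\eps}.\]
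\end{theorem}

With $1/3$ in place of $\alpha$ this is elementary, since three numbers are determined by their pairwise sums. Using only that case, our proof gives~\eqref{eq:introH} with the factor $(12-s)/(14-s)\geq11/13$.

\section{Combinatorial Lemmas}

The first lemma produces surrogates. It plays the role of the surrogate construction in~\cite{CCLLMS}, and its proof is the typization argument of~\cite{HRSV}. A \emph{rule} is a total computable function on strings that may use $O(\log r)$ bits of advice at stage $r$ and takes objects to objects.

\begin{lemma}\label{lem:surrogate}
Let $\ob$ and $\oc$ be objects, let $F_0,F_1,\ldots$ be rules, and put $\oa=F_0(\ob)$. There is an object $\ob'$ with $F_0(\ob')=\oa$ such that
\[H(\ob'\mid\oa,\oc)=H(\ob\mid\oa)\qquad\text{and}\qquad H(F_i(\ob'))=H(F_i(\ob))\quad\text{for all }i.\]
\end{lemma}
\begin{proof}
At stage $r$, let $W$ be the set of strings $\sigma$ of the same length as $\ob$ such that $F_0(\sigma)=\oa$ and, for all $i\leq m$,
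\[K(F_i(\sigma))\leq K(F_i(\ob)),\qquad K(\sigma\mid F_i(\sigma))\leq K(\ob\mid F_i(\ob)).\]
This set contains $\ob$, and it can be enumerated from $\oa$ and $O_m(\log r)$ bits. If $m=m(r)$ tends to infinity slowly enough, then (K3) gives $\log|W|\geq K(\ob\mid\oa)-o(r)$. By (K2) we can choose $\ob'\in W$ with $K(\ob'\mid\oa,\oc)\geq\log|W|-1$. For each $i$,
\[H(\ob)\leq H(\oa)+H(\ob'\mid\oa,\oc)\leq H(\ob')=H(F_i(\ob'))+H(\ob'\mid F_i(\ob'))\leq H(\ob),\]
where the last step bounds each summand by its counterpart for $\ob$. All these inequalities must therefore be equalities.
\end{proof}

Next we measure how much a line reveals about a point on it.

\begin{lemma}\label{lem:incidence}
Let $z$ be a planar point, $\psi$ an angle, $\oc$ an object, $w>0$, and $b\in(0,1]$. Suppose that $H(\psi_t\mid z_w,\oc)\geq bt$ for all $t\in[0,w]$. Put $\ell=\ell(z,\psi)$ and $p(t)=H(z_t\mid\oc)$.
\begin{enumerate}
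\item[(i)] If $0\leq t_0<t_1\leq w$, $a\geq0$, and $p(t)-p(t_0)\geq a(t-t_0)$ on $[t_0,t_1]$, then
\[I(z_{t_1}:\ell_w\mid z_{t_0},\oc)\geq(t_1-t_0)\,\phi(a,b).\]
\item[(ii)] We have
\[2I(z_w:\ell_w\mid\oc)\geq\min_{0\leq t\leq w}\big(p(t)+b(w-t)\big)+\min_{0\leq t\leq w}\big(p(t)+(2-b)(w-t)\big)\geq p(w).\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), we may assume $a>0$. Let $\tilde z=2^{\lfloor t_0r\rfloor}(z-z_{t_0})$. The pair $(\ell_w,z_{t_0})$ determines $\ell(\tilde z,\psi)_{t_1-t_0}$. Replacing $z$, $\oc$, and $w$ by $\tilde z$, $(\oc,z_{t_0})$, and $t_1-t_0$ therefore reduces us to the case $[t_0,t_1]=[0,w]$.

Let $C$ be a large constant depending on the bounds for $z$ and $\psi$. Fix $\eps>0$, take $\eta$ from Theorem~\ref{thm:RW}, and fix an integer $N>4/\eta$. Work at stage $r$ with $\delta=2^{-\lfloor wr\rfloor}$, and condition every complexity on $\oc$. The variables $\zeta$ and $\lambda$ range over $\delta\Z^2\cap[-C,C]^2$ and represent points and lines. For $0\leq j\leq N$, let $\zeta^j$ be $\zeta$ rounded to precision $\lfloor jwr/N\rfloor$, and let $\lambda^j$ be the angle of $\lambda$ rounded to that precision. With incidence understood as in Theorem~\ref{thm:RW}, define
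\begin{align*}
L&=\{\lambda\mid K(\lambda)\leq K(\ell_w)\},\\
L_\zeta&=\{\lambda\in L\text{ incident to }\zeta\mid K(\lambda\mid\lambda^j,\zeta)\leq K(\ell_w\mid\ell_w^j,z_w)\text{ for all }j\},\\
P&=\{\zeta\mid|L_\zeta|\geq M\text{ and }K(\zeta\mid\zeta^j)\leq K(z_w\mid z_w^j)\text{ for all }j\},
\end{align*}
where $M$ is the largest power of two not exceeding $|L_{z_w}|$. Then $\ell_w\in L_{z_w}$ and $z_w\in P$, so (K3) gives
\[\log M\geq K(\ell_w\mid z_w)-O(\log r),\qquad\log|P|\geq K(z_w)-O(\log r).\]
By (K1) and (K2), the proportion of $P$ with a given value of $\zeta^j$ is at most $2^{-K(z_w^j)+O(\log r)}\leq\delta^{aj/N-o(1)}$. Similarly, in any $M$-element subset of $L_\zeta$, the proportion with a given value of $\lambda^j$ is at most $2^{-K(\ell_w^j\mid z_w)+O(\log r)}\leq\delta^{bj/N-o(1)}$. By the choice of $N$, Theorem~\ref{thm:RW} applies for a set of stages belonging to $\U$. At those stages,
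\[K(\ell_w)\geq\log|L|\geq K(\ell_w\mid z_w)+(\phi(a,b)-\eps)wr-O(\log r).\]
This proves (i).

For (ii), let $\check p$ be the greatest convex minorant of $p$ on $[0,w]$. Fix $N$. For $0\leq j\leq2N$, let $t_j$ be the least minimizer of $p(t)-jt/N$, and put $t_{2N+1}=w$. Then $0=t_0\leq t_1\leq\cdots\leq t_{2N+1}$. On $[t_j,t_{j+1}]$, part (i) applies with $a=j/N$, and $\check p'\leq(j+1)/N$ almost everywhere. Summing by the chain rule and letting $N\to\infty$ gives
\[I(z_w:\ell_w\mid\oc)\geq\int_0^w\phi(\check p'(t),b)\,dt.\]
Since $\int_0^w\min\{\check p',a\}=\min_t(p(t)+a(w-t))$ and $\int_0^w\check p'=p(w)$, both inequalities follow from~\eqref{eq:phi}.
\end{proof}

The theorem of Katz and Tardos takes the following form.

\begin{lemma}\label{lem:sums}
Let $\eps\in(0,\alpha)$, and let $k$ be as in Theorem~\ref{thm:KT}. Let $\theta^1,\ldots,\theta^k$ be points of $\R$ with $\theta^i\not\equiv_t\theta^j$ for all $i\neq j$. For every object $\oc$,
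\[\max_{i<j}H\big((\theta^i+\theta^j)_t\mid\oc\big)\geq(\alpha-\eps)\min_iH(\theta^i_t\mid\oc).\]
\end{lemma}
\begin{proof}
For a set of stages belonging to $\U$, the numbers $a_i=\theta^i_t$ are distinct. At such a stage let $m=\max_{i<j}K(a_i+a_j\mid\oc)$, and let $S$ be the set of rationals with complexity at most $m$ given $\oc$. Enumerate the $k$-tuples of distinct elements of $2^{-\lfloor tr\rfloor}\Z$, in a fixed bounded interval containing the $a_i$, whose pairwise sums lie in $S$. Keep a tuple if it shares no entry with a tuple kept earlier. If $N$ tuples are kept, then Theorem~\ref{thm:KT} gives $cN^{\alpha-\eps}\leq|S|\leq2^m$. The tuple $(a_1,\ldots,a_k)$ is eventually enumerated, so some $a_i$ is one of the $kN$ entries that are kept. By (K3), $K(a_i\mid\oc)\leq m/(\alpha-\eps)+O(\log r)$.
\end{proof}

The last lemma of this section is a statement about real functions, in the spirit of Mann's theorem on the density of sumsets~\cite{Mann}.

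\begin{lemma}\label{lem:density}
Let $\gamma\in(0,1)$, and let $a,q,\omega:[0,1]\to[0,1]$ be measurable. Suppose that $\int_0^z\omega\leq\gamma z$ for all $z\in[0,1]$, and that
\[\omega(w-v)\geq\min\{1,a(v)+q(w)\}\qquad\text{whenever }v<w,\ a(v)>0,\text{ and }q(w)>0.\]
Let $S_a$ and $S_q$ be the closures of $\{a>0\}$ and $\{q>0\}$. If $v\in S_a$, $w\in S_q$, and $v\leq w$, then
\[\int_v^w(a+q)\leq\gamma(w-v).\]
\end{lemma}
\begin{proof}
For $t\leq m\leq t'$ we have
\begin{equation}\label{eq:blocks}
\int_t^ma\leq\int_{t'-m}^{t'-t}\omega\quad\text{if }t'\in S_q,\qquad\qquad\int_m^{t'}q\leq\int_0^{t'-m}\omega\quad\text{if }m\in S_a.
\end{equation}
These follow by integrating the hypothesis when $q(t')>0$ or $a(m)>0$, respectively, and they extend to the closures by continuity. By~\eqref{eq:blocks} and Lebesgue differentiation, $a\leq\gamma$ almost everywhere on $S_q$, and $q\leq\gamma$ almost everywhere on $S_a$.

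Choose $z_j\downarrow0$ with $\omega(z_j)\leq\gamma$. Then $a(t)+q(t+z_j)\leq\gamma$ whenever both terms are positive. Translation is continuous in $L^1$, so along a subsequence $q(t+z_j)\to q(t)$ for almost every $t$. Thus $a+q\leq\gamma$ at almost every point where both functions are positive. Combined with the previous paragraph, this gives
\begin{equation}\label{eq:overlap}
a+q\leq\gamma\quad\text{almost everywhere on }S_a\cap S_q.
\end{equation}

Let $Z$ consist of $v$, $w$, and all $t\in S_q\cap[v,w]$ for which some $m\in S_a\cap[t,w]$ satisfies $S_q\cap(t,m]=\emptyset$. This set contains $S_a\cap S_q\cap[v,w]$. If $t<t'$ are in $Z$, then $t'\in S_q$ and $[t,t')$ meets $S_a$. Hence every accumulation point of $Z$ is in $S_a\cap S_q$. It follows that $Z$ is closed and, by~\eqref{eq:overlap}, that $a+q\leq\gamma$ almost everywhere on $Z$.

Now let $(t,t')$ be a component of $[v,w]\setminus Z$, and let $m=\sup(S_a\cap[t,t'))\in S_a$. Then $a=0$ on $(m,t')$. Also $q=0$ on $(t,m)$: otherwise $S_q$ would meet $(t,m']$ for some $m'\in S_a\cap(t,t')$, and the last point of $S_q\cap(t,m']$ would belong to $Z$. Adding the two inequalities in~\eqref{eq:blocks} gives $\int_t^{t'}(a+q)\leq\gamma(t'-t)$. Summing over the components completes the proof.
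\end{proof}

\section{Kolmogorov Complexity Bound at All Precisions}\label{sec:all}

\begin{theorem}\label{thm:liminf}
Let $s\in(0,1]$, let $x,y\in\R^2$ be distinct, and let $\theta$ be the angle of $y-x$. Suppose that, as $r\to\infty$,
\begin{enumerate}
\item[(C1)] $K_r(y)\geq sr-o(r)$,
\item[(C2)] $K_{r,r}(y\mid x)\geq K_r(y)-o(r)$,
\item[(C3)] $K_{t,r}(\theta\mid y)\geq st-o(r)$, uniformly for $t\leq r$.
\end{enumerate}
Then
\[\liminf_{r\to\infty}\frac{K_{r,r}(|x-y|\mid x)}r\geq\kappa(s)\,s.\]
\end{theorem}

We assume (C1)--(C3) throughout this section and the next. From now on $x$ and $y$ denote the objects $(\lfloor x\rfloor_r)_r$ and $(\lfloor y\rfloor_r)_r$. We put $D=|x-y|$ and $\theta=\arg(y-x)$, using a branch of the argument that is continuous near the limiting value of $y-x$. For $t\in[0,1]$, define the \emph{profiles}
\[f(t)=H(x_t),\qquad g(t)=H(y_t),\qquad d(t)=H(D_t\mid x),\]
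\[\vartheta(t)=H(\theta_t\mid x),\qquad h(t)=H(y_t\mid x,D_1),\qquad G(t)=g(t)-2h(t).\]
Thus $h$ measures the information in $y$ that the distance misses. We call $u\in(0,1)$ a \emph{branching precision} if $h'(u)$ exists and is positive.

The hypotheses say that $g(t)\geq st$, $I(x:y)=0$, and $H(\theta_t\mid y)\geq st$. The last of these implies $f(t)\geq st$. Independence gives
\begin{equation}\label{eq:gh}
g(t)-h(t)=I(y_t:D_1\mid x)=d(1)-H(D_1\mid x,y_t)\geq d(t),
\end{equation}
with equality at $t=1$. It also gives $d(t)=H(D_t\mid x_t)$. So if $\gamma$ and $\bar\gamma$ are the lower and upper limits of $K_{r,r}(|x-y|\mid x)/r$, then
\begin{equation}\label{eq:dbounds}
\gamma t\leq d(t)\leq\bar\gamma t\qquad(0\leq t\leq1).
\end{equation}
We choose $\U$ so that $d(1)=\gamma$. Then
\begin{equation}\label{eq:tail}
d(1)-d(t)\leq\gamma(1-t)\qquad(0\leq t\leq1).
\end{equation}

\subsection{Linear and Radial Projections}

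\begin{lemma}\label{lem:window}
If $0<v\leq w\leq\min\{2v,1\}$, then
\begin{equation}\label{eq:window}
2d(w)-2d(v)\geq\min_{v\leq t\leq w}\big(g(t)+s(w-t)\big)+\min_{v\leq t\leq w}\big(g(t)+(2-s)(w-t)\big)-2g(v).
\end{equation}
Moreover, $g'-h'\geq\phi(g',s)$ almost everywhere. In particular, $G$ is nondecreasing, $h$ is $1$-Lipschitz, and $2\gamma\geq s$.
\end{lemma}
\begin{proof}
Let $\tilde y=2^{\lfloor vr\rfloor}(y-y_v)$ and $\ell=\ell(\tilde y,\theta-\pi/2)$. We have
\[\theta\equiv_v\arg(y_v-x),\qquad(y-y_v)\cdot(\cos\theta,\sin\theta)\equiv_{2v}D-|y_v-x|,\]
so $(x,D_w,y_v)$ determines $\ell_{w-v}$. By independence,
\[H(D_w\mid x,y_v)=I(y_w:x,D_w\mid y_v)\geq I(\tilde y_{w-v}:\ell_{w-v}\mid y_v).\]
Lemma~\ref{lem:incidence}(ii), with $b=s$, shows that this is at least half the right side of~\eqref{eq:window}. On the other hand, $H(D_w\mid x,y_v)$ is at most $d(w)-d(v)$, which proves~\eqref{eq:window}. It is also at most $I(y_w:D_1\mid x,y_v)$, the increment of $g-h$ on $[v,w]$. Letting $w\downarrow v$ gives $g'-h'\geq\phi(g',s)\geq g'/2$ almost everywhere. Thus $G'\geq0$ and $h'\leq1$. Finally, $2\gamma=g(1)+G(1)\geq s$.
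\end{proof}

\begin{lemma}\label{lem:radial}
Let $\rho=s/(2-s)$. For all $t\in[0,1]$,
\[\vartheta(t)\geq\rho t+\frac{1-\rho}2\,g(t)\geq st.\]
\end{lemma}
\begin{proof}
The line $\ell=\ell(y,\theta)$ passes through $x$, so $(x,\theta_t)$ determines $\ell_t$. By independence and Lemma~\ref{lem:incidence}(ii),
\[2\vartheta(t)\geq2I(y_t:x,\theta_t)\geq2I(y_t:\ell_t)\geq st+\min_{0\leq v\leq t}\big(g(v)+(2-s)(t-v)\big).\]
Average the bounds $g(v)\geq sv$ and $g(v)\geq g(t)-2(t-v)$ with weights $\rho$ and $1-\rho$. This shows that the minimum is at least $\rho st+(1-\rho)g(t)$. Both claims follow, since $(1+\rho)s=2\rho$ and $g(t)\geq st$.
\end{proof}

\subsection{Late Digits of the Pin}

We first record a form of Taylor's theorem. Let $t,\tau>0$ with $t+\tau\leq1$. Let $n$ be a unit normal to $y_\tau-x_t$, and put
\[\xi=\frac{(x-x_t)\cdot n}{|y_\tau-x_t|},\qquad\eta=(y-y_\tau)\cdot n,\qquad V=|x_t-y|,\qquad U=D-|x-y_\tau|+|x_t-y_\tau|.\]
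The difference $U-V$ is a mixed second difference of the distance function, whose mixed Hessian at $(x_t,y_\tau)$ is $-nn^{\mathsf T}/|y_\tau-x_t|$. Therefore
\begin{equation}\label{eq:taylor}
U\equiv_{t+\tau+\min\{t,\tau\}}V-\xi\eta,\qquad\text{and in particular}\qquad U\equiv_{t+\tau}V.
\end{equation}
The object $\oc=(x_t,y_\tau,V_{t+\tau})$ consists of $x_t$ and a function of $(x_t,y)$. Together with~\eqref{eq:taylor}, this shows that
\begin{equation}\label{eq:cell}
I(x:y\mid\oc)=0,\qquad\text{and}\qquad(x,\oc)\text{ and }(x,y_\tau,D_{t+\tau})\text{ determine each other.}
\end{equation}
The product $\xi\eta$ in~\eqref{eq:taylor} allows an argument of sum-product type.

\begin{lemma}\label{lem:add}
Let $t,\tau>0$ with $t+\tau<1$. Suppose that $f'(t)$, $h'(\tau)$, and $d'(t+\tau)$ exist, and that the first two are positive. Then
\[d'(t+\tau)\geq\min\{1,\,h'(\tau)+f'(t)/2\}.\]
\end{lemma}
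\begin{proof}
Let $0<a<h'(\tau)$ and $0<b<f'(t)/2$. Choose $w_0\in(0,\min\{t,\tau,1-t-\tau\})$ so that
\[h(\tau+w)-h(\tau)\geq aw\quad\text{and}\quad f(t+w)-f(t)\geq2bw\qquad(0\leq w\leq w_0).\]
Below, $w$ ranges over $(0,w_0]$. Rescale by putting
\[\tilde x=2^{\lfloor tr\rfloor}(x-x_t),\qquad\tilde\xi=2^{\lfloor tr\rfloor}\xi,\qquad\tilde\eta=2^{\lfloor\tau r\rfloor}\eta,\]
\[\tilde V=2^{\lfloor tr\rfloor+\lfloor\tau r\rfloor}(V-V_{t+\tau}),\qquad\tilde U=2^{\lfloor tr\rfloor+\lfloor\tau r\rfloor}(U-V_{t+\tau}).\]
By~\eqref{eq:taylor}, the line of slope $\tilde\xi$ through $z=(\tilde\eta,\tilde V)$ has intercept $\tilde V-\tilde\xi\tilde\eta\equiv_{w_0}\tilde U$. Call this line $\ell$, and let $J(w)=H(\tilde U_w\mid x,\oc)$. By~\eqref{eq:cell},
\begin{equation}\label{eq:J}
I(z_w:\ell_w\mid\oc)\leq I(z_w:x,\tilde U_w\mid\oc)=J(w)\leq d(t+\tau+w)-d(t+\tau).
\end{equation}

We now check the hypotheses of Lemma~\ref{lem:incidence} for $z$ and $\ell$, beginning with the slope. Since $\theta\equiv_{w_0}\arg(y_\tau-x_t)$, the triple $(x_t,y,\tilde\xi_w)$ determines $\ell(\tilde x,\theta)_w$. Lemma~\ref{lem:radial} allows us to apply Lemma~\ref{lem:incidence}(ii) to $\tilde x$ and $\theta$, so
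\[H(\tilde\xi_w\mid x_t,y)\geq I(\tilde x_w:y,\tilde\xi_w\mid x_t)\geq\frac{f(t+w)-f(t)}2\geq bw.\]
As $(x_t,y)$ determines $(z_{w_0},\oc)$, it follows that $H(\tilde\xi_w\mid z_{w_0},\oc)\geq bw$.

For the point, note that $y\mapsto(|x-y|,y\cdot n)$ is bi-Lipschitz near $y_\tau$. Hence $(x,D_1,y_\tau,\tilde\eta_w)$ determines $y_{\tau+w}$. Using~\eqref{eq:cell} again,
\[H(z_w\mid\oc)\geq H(\tilde U_w,\tilde\eta_w\mid x,\oc)\geq J(w)+H(\tilde\eta_w\mid x,D_1,y_\tau)\geq J(w)+aw.\]

Let $j=\inf_wJ(w)/w$. Lemma~\ref{lem:incidence}(i) and~\eqref{eq:J} give $J(w)\geq w\,\phi(j+a,b)$ for every $w$, so
\[j\geq\min\Big\{j+a,\frac{j+a+b}2,1\Big\}.\]
Since $a>0$, this forces $j\geq\min\{a+b,1\}$. By~\eqref{eq:J}, $d'(t+\tau)\geq j$. Now let $a\uparrow h'(\tau)$ and $b\uparrow f'(t)/2$.
\end{proof}

\begin{lemma}\label{lem:flat}
If $\gamma<1$ and $u$ is a branching precision, then $f(1-u)\geq s-2G(u)$.
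\end{lemma}
\begin{proof}
Put $a(t)=h'(t)$, $q(t)=f'(1-t)/2$, and $\omega(t)=d'(1-t)$ at those $t\in(0,1)$ where the derivative in question exists. At all other points, give $a$ and $q$ the value $0$ and $\omega$ the value $1$. By Lemma~\ref{lem:add} and~\eqref{eq:tail}, these functions satisfy the hypotheses of Lemma~\ref{lem:density}.

Let $v=\min S_a$, so that $v\leq u$ and $h(v)=0$. Let $w$ be the largest element of $\{v\}\cup(S_q\cap[v,u])$. Then $f(1-u)=f(1-w)$, and
\[h(w)+\frac{f(1-v)-f(1-w)}2\leq\gamma(w-v).\]
This is trivial if $w=v$, and it is Lemma~\ref{lem:density} otherwise. Since $f(1-v)\geq s-sv$ and $2\gamma\geq s$, we obtain $f(1-u)\geq s-2(\gamma w-h(w))$. Finally,~\eqref{eq:gh} and~\eqref{eq:dbounds} give $\gamma w-h(w)\leq G(w)$, and $G(w)\leq G(u)$ by Lemma~\ref{lem:window}.
\end{proof}

\subsection{Bisectors of Surrogate Points}

\begin{lemma}\label{lem:bisector}
Let $u$ be a branching precision and let $\eps\in(0,\alpha)$. There is an angle $\psi\equiv_u\theta$ such that, with $\ell=\ell(x,\psi)$, the following hold for all $t\in[0,1-u]$.
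\begin{enumerate}
\item[(i)] $I(x:\ell_{1-u}\mid x_t)\leq H(D_1\mid x,y_u,D_{t+u})$.
\item[(ii)] $I(x:\ell_t)\leq g(u+t)-g(u)$.
\item[(iii)] If $t>u$, then $H(\psi_t\mid x)\geq(1-\alpha)\vartheta(u)+\alpha\vartheta(t)-\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Construction.} Apply Lemma~\ref{lem:surrogate} repeatedly, with $\ob=(x,y)$, with $\oa=(x,D_1,y_u)$, and with $\oc$ the list of surrogates already chosen. For the rules, take all finite tuples formed from $y_u$ and from $x_t$, $y_t$, $D_t$, $\theta_t$, and $(|x_t-y|)_{t+u}$ with $t$ rational. We obtain points $y^1,y^2,\ldots$ in the same dyadic square $y_u$ as $y$, with $|x-y^i|=D+O(2^{-r})$. Every complexity formed from the listed objects is the same for $(x,y^i)$ as for $(x,y)$, and for $i<j$,
\begin{equation}\label{eq:fresh}
H(y^j\mid x,y^i)=H(y\mid x,D_1,y_u)=h(1)-h(u).
\end{equation}
If $y^i\equiv_ty^j$ for some rational $t\in(u,1)$, then the left side of~\eqref{eq:fresh} would be at most $h(1)-h(t)$. This is impossible because $h'(u)>0$. Hence
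\begin{equation}\label{eq:separated}
|y^i-y^j|=2^{-ur+o(r)}.
\end{equation}

\emph{Choice of a pair.} Let $\theta^i=\arg(y^i-x)$ and $\psi^{ij}=(\theta^i+\theta^j)/2$. All these angles are $\equiv_u\theta$, and~\eqref{eq:separated} shows that $\theta^i\not\equiv_t\theta^j$ for $t>u$. Let $k$ be given by Lemma~\ref{lem:sums} for $\eps/2$. The functions $t\mapsto H(\psi^{ij}_t\mid x)$ on $[0,1]$ are $1$-Lipschitz and vanish at $0$, so they form a totally bounded family. By Ramsey's theorem there are $k$ indices such that the functions attached to their pairs are within $\eps/2$ of one another. For each $t>u$, Lemma~\ref{lem:sums} with $\oc=(x,\theta_u)$ provides a pair of these indices with
\[H(\psi^{ij}_t\mid x)\geq\vartheta(u)+(\alpha-\eps/2)(\vartheta(t)-\vartheta(u)).\]
So every pair of these indices satisfies (iii) for all $t$. Fix one such pair $i<j$, and write $y'=y^i$, $y''=y^j$, and $\psi=\psi^{ij}$.

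\emph{Information in the bisector.} Up to errors $O(2^{-r})$, the vector $y'-y''$ is a multiple of $n(\psi)$ and the midpoint of $y'$ and $y''$ lies on $\ell$. By~\eqref{eq:separated}, the pair $(y'_{u+t},y''_{u+t})$ therefore determines $\ell_t$. As $I(x:y')=0$,
\[I(x:\ell_t)\leq I(x:y''_{u+t}\mid y')\leq H(y''_{u+t}\mid y_u)=g(u+t)-g(u).\]
This is (ii).

By continuity, it suffices to prove (i) for rational $t>0$. Use~\eqref{eq:taylor} with $\tau=u$. The corresponding expansions for $y'$ and $y''$ give $|x_t-y'|\equiv_{t+u}|x_t-y''|$. Thus $(x_t,y')$ determines $(x_t,y_u,(|x_t-y''|)_{t+u})$. Transferring from $y''$ to $y$ and then using~\eqref{eq:cell}, we find
\[H(y''\mid x_t,y')\leq H(y\mid x_t,y_u,V_{t+u})=H(y\mid x,y_u,D_{t+u}).\]
Together with~\eqref{eq:fresh}, this yields
\begin{align*}
I(x:\ell_{1-u}\mid x_t)&\leq I(x:y',y''\mid x_t)\\
&=H(y''\mid x_t,y')-H(y''\mid x,y')\\
&\leq H(y\mid x,y_u,D_{t+u})-H(y\mid x,y_u,D_1)\\
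&=H(D_1\mid x,y_u,D_{t+u}).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:angle}
For all $u\in[0,1]$, we have $\vartheta(u)\geq h(u)+\frac34s\,(u-h(u))$.
\end{lemma}
\begin{proof}
Let $S$ be the closure of the set consisting of $0$ and the branching precisions. We claim that
\begin{equation}\label{eq:after}
g(v+t)-g(v)\geq st/2\qquad(v\in S,\ 0\leq t\leq1-v).
\end{equation}
This is clear for $v=0$, so by continuity we may assume that $v$ is a branching precision. The angle that Lemma~\ref{lem:bisector} provides for $v$ satisfies $H(\psi_t\mid x)\geq s\min\{t,v\}\geq svt$. Lemma~\ref{lem:incidence}(ii) gives $I(x:\ell_t)\geq f(t)/2\geq st/2$, and Lemma~\ref{lem:bisector}(ii) gives~\eqref{eq:after}.

On each component of $(0,u)\setminus S$ the function $h$ is constant, so by~\eqref{eq:after}, $G$ increases by at least $s/2$ times the length of the component. At almost every point of $S$ where $h'=0$,~\eqref{eq:after} gives $G'=g'\geq s/2$. At almost every point where $h'>0$, Lemma~\ref{lem:window} gives $g'-h'\geq\min\{(g'+s)/2,1\}$, and hence $G'\geq\min\{s,1-h'\}\geq s(1-h')$. Integrating, we get $G(u)\geq\frac s2(u-h(u))$. By Lemma~\ref{lem:radial},
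\[\vartheta(u)-h(u)\geq\rho(u-h(u))+\frac{1-\rho}2G(u)\geq\frac{3-s}{4-2s}\,s\,(u-h(u))\geq\frac34s\,(u-h(u)).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liminf}]
We may assume that $\gamma<s$. Then $h(1)=g(1)-\gamma\geq s-\gamma>0$. Since $h$ is absolutely continuous, there are branching precisions $u$ with $h(u)$ arbitrarily close to $h(1)$. Fix a branching precision $u$ and a small $\eps>0$ with $\eps<(1-\alpha)\vartheta(u)$. Take $\psi$ and $\ell$ from Lemma~\ref{lem:bisector}, and set
\[b=\min\Big\{s,\ \alpha s+\frac{(1-\alpha)\vartheta(u)-\eps}{1-u}\Big\}.\]
Then $H(\psi_t\mid x)\geq bt$ on $[0,1-u]$. For $t\leq u$ this holds because $\psi\equiv_u\theta$ and $\vartheta(t)\geq st$, and for $t>u$ it follows from Lemma~\ref{lem:bisector}(iii). So Lemma~\ref{lem:incidence} applies to $x$ and $\ell$ with $w=1-u$. In the other direction, Lemma~\ref{lem:bisector}(i) and~\eqref{eq:tail} give
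\begin{equation}\label{eq:upper}
I(x:\ell_{1-u}\mid x_t)\leq d(1)-d(t+u)\leq\gamma(1-u-t)\qquad(0\leq t\leq1-u).
\end{equation}

We draw two conclusions from~\eqref{eq:upper}. First, $b<s$; otherwise Lemma~\ref{lem:incidence}(i) with $a=s$ would give $I(x:\ell_{1-u})\geq s(1-u)$. Second, $f(t)-(2-b)t$ attains its minimum over $[0,1-u]$ at $1-u$. Indeed, at any earlier minimizer $t$, Lemma~\ref{lem:incidence}(i) with $a=2-b$ would give $I(x:\ell_{1-u}\mid x_t)\geq1-u-t$.

The two minima in Lemma~\ref{lem:incidence}(ii) are therefore $b(1-u)$ and $f(1-u)$. Hence
\begin{align*}
2\big(\gamma-h(u)-G(u)\big)&=2H(D_1\mid x,y_u)\tag{by~\eqref{eq:gh}}\\
&\geq2I(x:\ell_{1-u})\tag{by Lemma~\ref{lem:bisector}(i)}\\
&\geq b(1-u)+f(1-u)\tag{by Lemma~\ref{lem:incidence}(ii)}\\
&\geq\alpha s(1-u)+(1-\alpha)\vartheta(u)-\eps+s-2G(u).\tag{by Lemma~\ref{lem:flat}}
\end{align*}
The terms involving $G(u)$ cancel. Since $\frac34(1-\alpha)\geq\alpha$ and $u\geq h(u)$, Lemma~\ref{lem:angle} gives
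\[(1-\alpha)\vartheta(u)\geq(1-\alpha)h(u)+\alpha s(u-h(u)).\]
Letting $\eps\to0$, we arrive at
\[2\gamma\geq(1+\alpha)s+(3-\alpha-\alpha s)\,h(u).\]
Finally, let $h(u)$ approach $h(1)\geq s-\gamma$. This gives $(5-\alpha-\alpha s)\gamma\geq(4-\alpha s)s$.
\end{proof}

\section{Kolmogorov Complexity Bound at Infinitely Many Precisions}

If we may choose the precision, Theorem~\ref{thm:liminf} can be combined with~\eqref{eq:window} to remove the loss altogether.

\begin{theorem}\label{thm:limsup}
If the hypotheses of Theorem~\ref{thm:liminf} hold and $s\leq0.87$, then
\[\limsup_{r\to\infty}\frac{K_{r,r}(|x-y|\mid x)}r\geq s.\]
\end{theorem}
\begin{proof}
Suppose instead that $\bar\gamma=s-\eps$ with $\eps>0$. Theorem~\ref{thm:liminf} gives $\gamma\geq0.852s$, and since $s\leq0.87$, it follows that $1+\gamma\geq2s$. Define
\[k(t)=g(t)-(2-s)t,\qquad Z(t)=\min_{[0,t]}k+2t-2d(t),\qquad M=\sup_{0<t\leq1}\frac{Z(t)}t.\]
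From $g(t)\geq st$ and $d(t)\leq st$ we get $0\leq M\leq2$. For $0<v\leq w\leq\min\{2v,1\}$, inequality~\eqref{eq:window} has the two consequences
\begin{align}
Z(w)&\leq2\big(g(v)-d(v)\big),\label{eq:P1}\\
d(w)-d(v)&\geq w-v-\Big(k(v)-\min_{[v,w]}k\Big).\label{eq:P2}
\end{align}
For~\eqref{eq:P1}, bound the first minimum in~\eqref{eq:window} below by $sw$. For~\eqref{eq:P2}, use $g(t)\geq(2-s)t+\min_{[v,w]}k$ in both minima. Taking $w=2v$ in~\eqref{eq:P2}, and using~\eqref{eq:dbounds} and $1+\gamma\geq2s$, we obtain
\begin{equation}\label{eq:P3}
\min_{[v,2v]}k\leq k(v)-2\eps v\qquad(0<v\leq1/2).
\end{equation}

It follows that $k$ takes negative values arbitrarily close to $0$. Otherwise $\lambda=\liminf_{t\to0}k(t)/t$ would be nonnegative. We could then find a small $v$ with $k(v)\leq(\lambda+\eps/2)v$ and $k\geq(\lambda-\eps)v$ on $[v,2v]$, contrary to~\eqref{eq:P3}.

Now fix $w\in(0,1]$, and let $v_0$ minimize $k$ on $[0,w/2]$. By the previous paragraph, $v_0>0$. By~\eqref{eq:P3}, $k$ falls below $k(v_0)$ somewhere in $(w/2,2v_0]$. Let $v$ be the least point of $[w/2,2v_0]$ with $k(v)=k(v_0)$. Then $k\geq k(v_0)$ on $[v_0,v]$, so~\eqref{eq:P2} gives $v-d(v)\leq v_0-d(v_0)$. Therefore
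\[g(v)-d(v)=k(v)+2v-2d(v)-\big(sv-d(v)\big)\leq Z(v_0)-\eps v.\]
Since $v_0\leq w/2\leq v\leq w$, inequality~\eqref{eq:P1} yields
\[Z(w)\leq2Z(v_0)-2\eps v\leq(M-\eps)w.\]
As $w$ was arbitrary, this contradicts the definition of $M$.
\end{proof}

\section{Hausdorff and Packing Dimension Bounds}

It remains to pass from points to sets. Table~\ref{tab:compare} compares the resulting Hausdorff dimension bound with the earlier ones.

\begin{table}[ht]
\centering
\begin{tabular}{l|cccc}
$\dimH E$&$0.25$&$0.5$&$0.75$&$1$\\\hline
Shmerkin and Wang~\cite{ShmWang}&$0.132$&$0.280$&$0.443$&$0.618$\\
Fiedler and Stull~\cite{FieStu}&$0.097$&$0.285$&$0.508$&$0.750$\\
Cholak et al.~\cite{CCLLMS}&$0.187$&$0.375$&$0.562$&$0.750$\\
Theorem~\ref{thm:classical}(i)&$0.215$&$0.429$&$0.641$&$0.852$
\end{tabular}
\medskip
\caption{Lower bounds on $\sup_{x\in E}\dimH(\Delta_xE)$, rounded down.}
\label{tab:compare}
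\end{table}

\begin{theorem}\label{thm:classical}
Let $E\subseteq\R^2$ be analytic, with $0<\dimH E\leq1$.
\begin{enumerate}
\item[(i)] We have $\displaystyle\sup_{x\in E}\dimH(\Delta_xE)\geq\kappa(\dimH E)\dimH E>0.852\dimH E$.
\item[(ii)] If $\dimH E\leq0.87$, then $\displaystyle\sup_{x\in E}\dimP(\Delta_xE)\geq\dimH E$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $0<s<s'<\dimH E$. Since $\kappa$ is continuous, it is enough to find $x\in E$ with $\dimH(\Delta_xE)\geq\kappa(s)s$ and, when $s\leq0.87$, with $\dimP(\Delta_xE)\geq s$.

By Frostman's lemma for analytic sets~\cite{Mattila}, some compact subset of $E$ supports an $s'$-Frostman probability measure $\mu$. If $\mu$ gives positive mass to a line, then $E$ meets that line in a set of dimension at least $s'$, and any pin in this intersection will do. Otherwise, let $\mu_1$ and $\mu_2$ be the normalized restrictions of $\mu$ to two disjoint closed discs of positive mass, and take $\Gamma$ from Theorem~\ref{thm:OSW}. Let the oracle $A$ compute the $\mu_1$- and $\mu_2$-masses of all dyadic squares.

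We claim that almost every $(x,y)\in\Gamma$ satisfies (C1)--(C3). By (K2) and the Frostman condition, the set of $y$ with $K_r(y)<sr-2\log r$ has measure $O(r^{-2})$. For fixed $y$ and $t\leq r$, the points $x$ with $K_{t,r}(\theta\mid y)<st-3\log r$ lie in at most $2^{st}r^{-3}$ strips of width $O(2^{-t})$ through $y$. Summing over $t$, we see that the corresponding pairs form a subset of $\Gamma$ of measure $O(r^{-2})$. Finally, write $Q_r(z)$ for the dyadic square of side $2^{-r}$ containing $z$. Outside a set of pairs of measure at most $r^{-2}$, (K2) and then (K4) give
\[K(\lfloor x\rfloor_r,\lfloor y\rfloor_r)\geq-\log\big(\mu_1(Q_r(x))\,\mu_2(Q_r(y))\big)-2\log r\geq K_r(x)+K_r(y)-O(\log r).\]
The claim follows from (K1) and the Borel--Cantelli lemma. By Fubini's theorem, we can fix $x\in\operatorname{supp}\mu_1$ such that (C1)--(C3) hold for all $y$ in a set $Y$ with $\mu_2(Y)>0$.

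Let $\nu$ be the image of $\mu_2$ under $y\mapsto|x-y|$. It is supported on a compact subset of $\Delta_xE$. Let $m_r$ be the distribution of the integer $\big\lfloor2^r|\lfloor x\rfloor_r-\lfloor y\rfloor_r|\big\rfloor$ when $y$ is drawn from $\mu_2$. Relative to $A$, this distribution is computable from $r$ and $\lfloor x\rfloor_r$. So for $y\in Y$ and $D=|x-y|$, (K4) gives
\[\nu\big([D-2^{-r},D+2^{-r}]\big)\leq\sum_{|j-2^rD|\leq5}m_r(j)\leq2^{-K_{r,r}(D\mid x)+O(\log r)}.\]
By Theorem~\ref{thm:liminf}, the lower local dimension of $\nu$ is at least $\kappa(s)s$ on a set of positive $\nu$-measure. If $s\leq0.87$, then by Theorem~\ref{thm:limsup} its upper local dimension is at least $s$ on such a set. The mass distribution principles for Hausdorff and packing dimension~\cite[Proposition 2.3]{Falconer} now give the two required bounds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BIY} W. Burstein, A. Iosevich, and A. Yavicoli, \emph{Falconer's conjecture through descent and chaining}, arXiv:2611.14867.

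\bibitem{CCLLMS} P. Cholak, M. Cs\"ornyei, N. Lutz, P. Lutz, E. Mayordomo, and D. M. Stull, \emph{Algorithmic information bounds for distances and orthogonal projections}, arXiv:2509.05211.

\bibitem{CsoStu} M. Cs\"ornyei and D. M. Stull, \emph{Improved bounds for radial projections in the plane}, arXiv:2508.18228.

\bibitem{Falconer} K. Falconer, \emph{Techniques in Fractal Geometry}, Wiley, 1997.

\bibitem{FieStu} J. B. Fiedler and D. M. Stull, \emph{Pinned distances of planar sets with low dimension}, arXiv:2408.00889.

\bibitem{HRSV} D. Hammer, A. Romashchenko, A. Shen, and N. Vereshchagin, \emph{Inequalities for Shannon entropy and Kolmogorov complexity}, J. Comput. System Sci. 60 (2000), 442--464.

\bibitem{IosYav} A. Iosevich and A. Yavicoli, \emph{Improved dimension bounds for Falconer's distance problem in the plane}, arXiv:2610.05500.

\bibitem{KatTar} N. H. Katz and G. Tardos, \emph{A new entropy inequality for the Erd\H{o}s distance problem}, in Towards a Theory of Geometric Graphs, Contemp. Math. 342, Amer. Math. Soc., 2004, 119--126.

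\bibitem{KelShm} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. 29 (2019), 1886--1948.

\bibitem{LiVit} M. Li and P. Vit\'anyi, \emph{An Introduction to Kolmogorov Complexity and Its Applications}, 4th ed., Springer, 2019.

\bibitem{LutLut18} J. H. Lutz and N. Lutz, \emph{Algorithmic information, plane Kakeya sets, and conditional dimension}, ACM Trans. Comput. Theory 10 (2018), article 7.

\bibitem{Mann} H. B. Mann, \emph{A proof of the fundamental theorem on the density of sums of sets of positive integers}, Ann. of Math. 43 (1942), 523--527.

\bibitem{Mattila} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{OAIFal} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint, 2026, github.com/openai/math.

\bibitem{OAIPin} OpenAI, \emph{The weak pinned planar distance theorem}, preprint, 2026, github.com/openai/math.

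\bibitem{OSW} T. Orponen, P. Shmerkin, and H. Wang, \emph{Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem}, Geom. Funct. Anal. 34 (2024), 164--201.

\bibitem{RenWang} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem{ShmWang} P. Shmerkin and H. Wang, \emph{On the distance sets spanned by sets of dimension $d/2$ in $\R^d$}, arXiv:2112.09044.

\bibitem{SolTot} J. Solymosi and Cs. D. T\'oth, \emph{Distinct distances in the plane}, Discrete Comput. Geom. 25 (2001), 629--634.

\bibitem{Stull} D. M. Stull, \emph{Pinned distance sets using effective dimension}, arXiv:2207.12501.

\bibitem{Szekely} L. A. Sz\'ekely, \emph{Crossing numbers and hard Erd\H{o}s problems in discrete geometry}, Combin. Probab. Comput. 6 (1997), 353--358.

\end{thebibliography}

\end{document}
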